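# Optimal concentration for log-concave measures and Schatten balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the infimum convolution conjecture of Latała and Wojtaszczyk, up to a factor $C\log(N+1)$, for every log-concave measure on $\mathbb R^N$. The previous loss was a power of $N$. For rectangular Schatten balls, and for all log-concave matrix laws invariant under the unitary group of the longer side, we prove the conjecture with a universal constant. Along the way we prove the generalized dual Sudakov conjecture of Mendelson, Milman and Paouris in full.

## 1. Introduction

Juhos, Kabluchko and Prochno [JKP] study the uniform measure on Schatten balls of rectangular matrices. They obtain Gaussian limits for marginals of the operator-norm ball, and large deviation principles for singular values. A broader question lies behind such results: in a given dimension, how large can the deviations of an *arbitrary* observable be? The conjectured answer, for every log-concave measure, is that linear functionals are the worst case.

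Throughout, $\mu$ is a centered log-concave probability measure with a density on $\mathbb R^N$, and $X\sim\mu$. The letters $C,c,C_0,\dots$ denote positive universal constants, and $\asymp$ means equality up to such constants. We write $B_2$ for the Euclidean unit ball, $\|\cdot\|_K$ for the gauge of $K$, and $\mathcal N(A,K)$ for the least number of translates of $K$ covering $A$.

The centroid body $Z_p=Z_p(\mu)$ is the symmetric convex body with support function
$$h_p(\theta)=(\mathbb E|\langle\theta,X\rangle|^p)^{1/p}.$$
Let $\Lambda^*$ be the Legendre transform of $\Lambda(\theta)=\log\mathbb E\cosh\langle\theta,X\rangle$. For symmetric $\mu$ this is Cramér's rate function. Put $(f\square\varphi)(x)=\inf_y\{f(y)+\varphi(x-y)\}$.

We say that $\mu$ has **optimal concentration with constant $\beta$** if, for all $p\ge2$, Borel sets $A$ and bounded Borel functions $f$,
$$\mu(A+\beta Z_p)\ge\min\{e^p\mu(A),\,3/4\},\tag{1}$$
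$$1-\mu(A+\beta Z_p)\le e^{-p}(1-\mu(A))\quad\text{when }\mu(A)\ge1/2,\tag{2}$$
$$\int e^{f\square\Lambda^*(\cdot/\beta)}\,d\mu\int e^{-f}\,d\mu\le1.\tag{3}$$

Latała and Wojtaszczyk [LW] conjectured that symmetric log-concave measures satisfy the infimum convolution inequality (3), and the concentration inequality (2), with a universal $\beta$. Linear functionals show that the cost $\Lambda^*$ and the bodies $Z_p$ are best possible up to scaling by constants.

### Previous results

The conjecture holds for product measures, rotation-invariant measures and uniform measures on $\ell_r^N$ balls [LW]. For general measures, Latała and Nayar [LN] obtained $\beta\le CN^{5/12}$.

Three consequences of the conjecture were proved in 2026:

- the Kannan–Lovász–Simonovits (KLS) conjecture [BKL, SZ, BaK];
- the logarithmic Sobolev inequality for subgaussian log-concave measures [O1];
- the comparison of weak and strong moments of norms [Z].

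Inserting KLS into the argument of [LN] gives $\beta\le CN^{1/3}$. I know of no earlier subpolynomial bound.

Two related conjectures concern covering numbers. Latała's Sudakov minoration conjecture [La] is known for unconditional measures [BMM]. Its dual form was posed by Mendelson, Milman and Paouris [MMP], who proved it for ellipsoids and, up to logarithmic factors, for cubes.

### New results

**Theorem 1.** Every centered log-concave measure on $\mathbb R^N$ has optimal concentration with constant $C\log(N+1)$.

Let $\mathbb K\in\{\mathbb R,\mathbb C\}$ and $m\le n$. Let $\mathbb B_r\subset\mathbb K^{m\times n}$ be the unit ball of the Schatten $r$-norm. When $\mathbb K=\mathbb R$, "unitary" means orthogonal.

**Theorem 2.** Every log-concave measure on $\mathbb K^{m\times n}$ that is invariant under right multiplication by unitary $n\times n$ matrices has optimal concentration with a universal constant.

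In particular, this holds for the uniform measure on $\mathbb B_r$, uniformly in $m$, $n$ and $1\le r\le\infty$. For this measure, (1) and (2) also hold with $\beta Z_p$ replaced by
$$Cm^{-1/r}\big((p/n)^{1/2}\,\mathbb B_2+(p/n)^{1/r}\,\mathbb B_r\big)\qquad(r\le2),$$
$$Cm^{-1/r}\big((p/n)^{1/2}\,\mathbb B_2\cap(p/n)^{1/r}\,\mathbb B_r\big)\qquad(r\ge2).$$

**Theorem 3.** Let $\mu$ be centered and log-concave on $\mathbb R^N$, and let $p\ge1$.

(a) For every symmetric convex body $B$,
$$\mathcal N\big(Z_p,\;C\,\mathbb E\|X\|_B\cdot B\big)\le e^p.$$

(b) For every bounded $T\subset\mathbb R^N$, with $w=\mathbb E\sup_{t\in T}|\langle t,X\rangle|$,
$$\mathcal N\big(T,\;C\log(N+1)\,w\,Z_p^\circ\big)\le e^p.$$
For the measures of Theorem 2 the logarithm can be omitted.

Part (a) is the conjecture of [MMP]. Part (b) is Latała's conjecture up to a logarithm. For general measures I do not remove the logarithm from Theorem 1 or Theorem 3(b).

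The proof has three steps. First we prove Theorem 3(a) by a self-improvement argument. Next we deduce that every set of measure $e^{-p}$ carries a subgaussian measure with density at most $e^{5p}$ relative to $\mu$. Finally we show that any two such measures are close to being translates of each other. This forces optimal transport plans to move most points by only a bounded multiple of $\log(N+1)\,Z_p$.

## 2. Results used

The first four results below are taken from recent preprints and are used as stated.

**(T1) Weak and strong moments** [Z, Theorem 1.1]. For every seminorm and $p\ge1$,
$$(\mathbb E\|X\|^p)^{1/p}\le\mathbb E\|X\|+(2+2e)\sup\{h_p(\theta):|\langle\theta,\cdot\rangle|\le\|\cdot\|\}.$$

**(T2) Logarithmic Brunn–Minkowski inequality** [O2]. Let $L_0,L_1$ be origin-symmetric convex bodies and $0<\lambda<1$. Then
$$\{x:\langle x,\xi\rangle\le h_{L_0}(\xi)^{1-\lambda}h_{L_1}(\xi)^\lambda\text{ for all }\xi\}$$
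has volume at least $|L_0|^{1-\lambda}|L_1|^\lambda$. Here $h_L$ is the support function of $L$.

**(T3) Subgaussian transport inequality** [O1, Theorem 1.1 and Corollary 1.2]. Let $\eta$ be a log-concave probability measure with a density and with mean $z$. Suppose $\int e^{\langle\theta,x-z\rangle}d\eta\le e^{2|\theta|^2}$ for all $\theta$. Then $W_2(\nu,\eta)^2\le CH(\nu|\eta)$ for every $\nu$ with finite second moment. Here $H$ is relative entropy.

**(T4) Gaussian comparison.** Let $G$ be a standard Gaussian vector, and consider the condition
$$a^{-1}\,\mathbb E\|G\|\le\mathbb E\|X\|\le b\,\mathbb E\|G\|\quad\text{for all seminorms}.\tag{G}$$
If $\mu$ is isotropic, (G) holds with $a=b=C\sqrt{\log(N+1)}$ [B, Theorem 1.2]. This combines work of Eldan–Lehec [EL], Bizeul–Klartag [BK] and Letwin [Le].

**(T5) Log-concave projection** [DSS, Theorem 2.2 and Remark 2.3]. Let $\rho$ be an absolutely continuous probability measure with finite first moment. Among log-concave probability densities $g$, there is one that maximizes $\int\log g\,d\rho$. It satisfies $\int\phi g\,dx\le\int\phi\,d\rho$ for every convex $\phi$.

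We also use standard facts on log-concave measures [BGVV]. Borell's lemma gives
$$Z_p\subset Z_q\subset C(q/p)Z_p\qquad(1\le p\le q).\tag{4}$$
For symmetric $\mu$, (4) and the Paley–Zygmund inequality give a constant $C_0\ge1$ with
$$\mathbb P\big(\langle\theta,X\rangle\ge h_p(\theta)/2\big)>2e^{-C_0p}\qquad(p\ge1).\tag{5}$$
If $B$ is closed, convex and symmetric with $\mathbb E\|X\|_B\le1$, then (T1) for the gauge of $Z_p+B$ and Markov's inequality give
$$\mu\big(25(Z_p+B)\big)\ge1-e^{-p}.\tag{6}$$

An *optimal coupling* always refers to the cost $|x-y|^2$. We need two classical facts [V]. A probability measure dominated by a multiple of an optimal coupling is optimal between its own marginals. Also, if $(Y_0,Y_1)$ is optimal, then $s\mapsto H(\operatorname{law}((1-s)Y_0+sY_1)\,|\,\mu)$ is convex (McCann's displacement convexity).

## 3. The dual Sudakov conjecture

**Lemma 4.** Let $X'$ be an independent copy of $X$, let $\|\cdot\|$ be a norm, and fix $\theta\in\mathbb R^N$. Then
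$$\Psi(s,t)=\mathbb P\big(\langle\theta,X+X'\rangle\ge2s,\ \|X-X'\|\le2e^t\big)$$
is log-concave on $\mathbb R^2$.

*Proof.* The density of $\mu$ is proportional to $e^{-V}$, with $V:\mathbb R^N\to[0,\infty]$ convex and lower semicontinuous. The function $W(z,u)=V(z+u)+V(z-u)$ is jointly convex and even in $u$. Put
$$F(z,t)=\int_{\|u\|\le e^t}e^{-W(z,u)}\,du.$$
Then $\Psi(s,t)$ is a constant multiple of $\int_{\langle\theta,z\rangle\ge s}F(z,t)\,dz$. By Prékopa's theorem it suffices to prove that $F$ is log-concave.

Take $(z_0,t_0)$ and $(z_1,t_1)$ at which $F>0$, and let $(z_\lambda,t_\lambda)$ be their convex combination. For $j\in\{0,\lambda,1\}$ and a large integer $k$, define the origin-symmetric convex bodies
$$L_j=\{(u,y)\in\mathbb R^N\times\mathbb R^k:\ \|u\|\le e^{t_j},\ |y|+W(z_j,u)/k\le1\}.$$
Let $L$ be the set formed from $L_0,L_1$ in (T2). By the arithmetic–geometric mean inequality, $L\subset(1-\lambda)L_0+\lambda L_1$. Hence its points satisfy $|y|+W(z_\lambda,u)/k\le1$. Testing with vectors $\xi\in\mathbb R^N\times\{0\}$ shows that they also satisfy $\|u\|\le e^{t_\lambda}$.

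Thus $L\subset L_\lambda$, and $|L_\lambda|\ge|L_0|^{1-\lambda}|L_1|^\lambda$. Finally,
$$\frac{|L_j|}{|B_2^k|}=\int_{\|u\|\le e^{t_j}}\big(1-W(z_j,u)/k\big)_+^k\,du\longrightarrow F(z_j,t_j)$$
as $k\to\infty$. ∎

*Proof of Theorem 3(a).* Replacing $X$ by $X-X'$ enlarges $Z_p$ and at most doubles $\mathbb E\|X\|_B$. So we may assume that $\mu$ is symmetric and $\mathbb E\|X\|_B=1$.

Call $K\ge1$ *admissible* if $\mathcal N(Z_p,KB)\le e^p$ for all $p\ge1$. Since $Z_1\subset B$, (4) gives $Z_p\subset CpB$. The volume bound $\mathcal N(CpB,KB)\le(1+2Cp/K)^N$ shows that some finite $K$ is admissible. We will prove
$$K\text{ admissible}\ \Longrightarrow\ C_1\sqrt K\text{ admissible}.\tag{7}$$
Iterating (7) shows that $2C_1^2$ is admissible, which is the assertion.

For $p\le3$ one translate suffices, so let $p\ge3$. Fix $\theta$ and put $q=C_0p$. The set $25(Z_q+B)$ is covered by at most $e^q$ translates of $50KB$. By (5) and (6), one of them meets the half-space $\{\langle\theta,x\rangle\ge h_p(\theta)/2\}$ in a set of measure at least $e^{-2q}$. Requiring both $X$ and $X'$ to lie in this set gives
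$$\Psi\big(h_p(\theta)/2,\ \log(50K)\big)\ge e^{-4q},$$
where $\Psi$ is formed with $\|\cdot\|_B$. Markov's inequality and symmetry give $\Psi(0,\log2)\ge1/4$.

Set $\lambda=1/(8C_0)$ and $r=2(25K)^\lambda\le10\sqrt K$. By Lemma 4,
$$\Psi\big(\lambda h_p(\theta)/2,\ \log r\big)\ge\tfrac14e^{-p/2}\ge e^{-p}.$$
By Fubini's theorem there are points $x,x'$ with
$$\mu(x+2rB)\ge e^{-p},\qquad\|x-x'\|_B\le2r,\qquad\langle\theta,x+x'\rangle\ge\lambda h_p(\theta).$$
Their midpoint belongs to
$$E=\{z:\mu(z+3rB)\ge e^{-p}\}.$$
This set is closed and convex, and it does not depend on $\theta$. We have shown $h_E\ge\lambda h_p/2$, so $(\lambda/2)Z_p\subset E$.

Points of $E$ at mutual distances greater than $6r$ give disjoint translates of $3rB$, each of measure at least $e^{-p}$. Hence $\mathcal N(E,6rB)\le e^p$, as in Talagrand's proof of the Gaussian dual Sudakov inequality. Therefore $\mathcal N(Z_p,(12r/\lambda)B)\le e^p$, which proves (7). ∎

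## 4. Subgaussian pieces

In Sections 4–6 we assume (G), with arbitrary $a,b>0$. Note that $ab\ge1$.

**Lemma 5.** Let $p\ge1$.

(i) $\mathcal N(Z_p,Cb\sqrt p\,B_2)\le e^p$.

(ii) There is $T_p\subset Z_p^\circ$ with $|T_p|\le e^p$ such that, for all $x$,
$$\|x\|_{Z_p}\le\max_{\theta\in T_p}|\langle\theta,x\rangle|+\frac{Ca}{\sqrt p}|x|.$$

*Proof.* Let $S$ consist of $\lfloor e^p\rfloor+1$ points at mutual Euclidean distances at least $\delta>0$.

Suppose $S\subset Z_p$. The seminorm
$$\|x\|=\max_{v\ne v'\in S}\frac{|\langle x,v-v'\rangle|}{|v-v'|}$$
satisfies $\mathbb E\|X\|\le b\,\mathbb E\|G\|\le Cb\sqrt p$. Apply Theorem 3(a) to the norm $\|\cdot\|+\varepsilon|\cdot|$ with $\varepsilon$ small. Two points of $S$ lie in the same translate, so $\delta\le\|v-v'\|\le Cb\sqrt p$.

Suppose instead $S\subset Z_p^\circ$. Gaussian Sudakov minoration gives
$$c\delta\sqrt p\le\mathbb E\max_{\theta\in S}|\langle\theta,G\rangle|\le a\,\mathbb E\max_{\theta\in S}|\langle\theta,X\rangle|\le a|S|^{1/p}\le2ea.$$

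In each case, when $\delta$ exceeds the resulting bound, a maximal $\delta$-separated subset is a $\delta$-net with at most $e^p$ points. This proves (i). It also proves (ii), because $\|x\|_{Z_p}=\sup_{\theta\in Z_p^\circ}\langle\theta,x\rangle$. ∎

*Proof of Theorem 3(b).* Gaussian Sudakov minoration and (G) give $\mathcal N(T,Caw\,p^{-1/2}B_2)\le e^p$. The duality theorem of [AMS] states that $\mathcal N(B_2,CK^\circ)\le\mathcal N(K,B_2)^C$ for symmetric convex bodies $K$. With Lemma 5(i), it gives $\mathcal N(B_2,Cb\sqrt p\,Z_p^\circ)\le e^{Cp}$. Thus
$$\mathcal N(T,Cab\,wZ_p^\circ)\le e^{C'p}.$$
For $p\ge C'$, replace $p$ by $p/C'$ and use (4). For $p<C'$, use $T\subset wZ_1^\circ\subset CwZ_p^\circ$.

This proves (b) with $ab$ in place of the logarithm. The statement is linearly invariant, so (T4) applies. For matrices, use Proposition 10 below. ∎

Fix $\kappa=C_2b^2$, with $C_2$ a sufficiently large universal constant. Call a probability measure $\nu$ a **$p$-piece with center $z$** if
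$$\nu\le e^p\mu\qquad\text{and}\qquad\int e^{\langle\theta,x-z\rangle}d\nu(x)\le e^{p+\kappa|\theta|^2}\quad\text{for all }\theta.$$
If $\nu$ is a $p$-piece, then every probability measure $\nu'\le e^q\nu$ is a $(p+q)$-piece.

**Proposition 6.** If $p\ge2$ and $\mu(A)\ge e^{-p}$, then some $5p$-piece is concentrated on $A$.

*Proof.* Replace $A$ by a bounded subset of measure at least $e^{-p}/2$. By Lemma 5(i),
$$25Z_{2p}\subset S+RB_2,\qquad|S|\le e^{2p},\quad R=Cb\sqrt p.$$
Suppose that no $5p$-piece on $A$ has its center in $S$.

The probability densities $g$ relative to $\mu$ with $0\le g\le e^{5p}1_A$ form a nonempty, convex, weakly compact subset $\mathcal D$ of $L^2(\mu)$. Fix $z\in S$. By assumption, the weakly closed conditions
$$\int e^{\langle\theta,x-z\rangle-\kappa|\theta|^2}g(x)\,d\mu(x)\le e^{5p},\qquad\theta\in\mathbb R^N,$$
have no common solution in $\mathcal D$. By compactness, finitely many of them have none. Separation in finite dimension then gives a finitely supported probability measure $\omega_z$ such that
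$$F_z(x)=\int e^{\langle\theta,x\rangle-\kappa|\theta|^2}d\omega_z(\theta)$$
satisfies $\int F_z(x-z)g(x)\,d\mu>e^{5p}$ for every $g\in\mathcal D$. Consequently,
$$\mu\{x\in A:F_z(x-z)\le e^{5p}\}<e^{-5p},\tag{8}$$
since otherwise the normalized indicator of this set would belong to $\mathcal D$.

Let $\omega$ be the average of the $\omega_z$ over $z\in S$, and put
$$J(x)=\int\cosh\langle\theta,x\rangle\,e^{-\kappa|\theta|^2/2}d\omega(\theta),\qquad B=\{J\le4\}.$$
The set $B$ is closed, convex and symmetric. Since $\mathbb EJ(\sqrt\kappa G)=1$, we have $\mathbb P(\sqrt\kappa G\in B)\ge3/4$. Borell's lemma and (G) give $\mathbb E\|X\|_B\le Cb/\sqrt\kappa\le1/25$, provided $C_2$ is large. By (6),
$$\mu(25Z_{2p}+B)\ge1-e^{-2p}.$$

Every $x\in25Z_{2p}+B$ can be written $x=z+v+y$ with $z\in S$, $|v|\le R$ and $y\in B$. For $C_2$ large,
$$\langle\theta,v\rangle-\kappa|\theta|^2/2\le R^2/(2\kappa)\le p.$$
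Therefore $F_z(x-z)\le2e^p|S|J(y)\le8e^{3p}\le e^{5p}$. Summing (8) over $z$ gives $\mu(A)\le e^{-2p}+e^{-3p}<e^{-p}/2$, a contradiction. ∎

**Corollary 7.** If $p\ge2$ and $\rho\le e^p\mu$ is a probability measure, there is a $10p$-piece $\nu\le e^{11p}\rho$.

*Proof.* The set $A=\{d\rho/d\mu\ge1/2\}$ has $\rho(A)\ge1/2$, so $\mu(A)\ge e^{-2p}$. Proposition 6 gives a $10p$-piece $\nu\le e^{10p}1_A\mu\le2e^{10p}\rho$. ∎

## 5. Optimal transport

A piece need not be log-concave, and $\mu$ need not be subgaussian, so (T3) applies to neither. We construct an auxiliary measure that has both properties.

**Lemma 8.** Let $p\ge1$, and let $(Y_0,Y_1)$ be an optimal coupling of two $p$-pieces $\nu_0,\nu_1$. Then $U=Y_1-Y_0$ satisfies
$$\mathbb E|U-\mathbb EU|^2\le C\kappa p.$$

*Proof.* Centering of $\mu$ is not used here. Translate all the measures so that the centers of $\nu_0,\nu_1$ are $-d,d$. Put
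$$\rho=\tfrac12(\nu_0+\nu_1),\qquad\Sigma=\kappa I+d\otimes d,\qquad Q(\theta)=\langle\Sigma\theta,\theta\rangle.$$
Then
$$\int e^{\langle\theta,x\rangle}d\rho\le e^{p+\kappa|\theta|^2}\cosh\langle\theta,d\rangle\le e^{p+Q(\theta)}.\tag{9}$$

Let $\eta$ be the log-concave projection of $\rho$ from (T5). The density of $\mu$ is a competitor in that maximization, and its logarithm is $\rho$-integrable because $\rho\le e^p\mu$. Hence
$$H(\rho|\eta)\le H(\rho|\mu)\le p.$$
By (T5) and (9), the function $L(\theta)=\log\int e^{\langle\theta,x\rangle}d\eta$ satisfies $L\le p+Q$.

Let $\theta_0$ maximize $L-2Q$. The maximum is nonnegative, so $Q(\theta_0)\le p$ and $L(\theta_0)\le2p$. The tilted measure $d\eta'=e^{\langle\theta_0,x\rangle-L(\theta_0)}d\eta$ is log-concave, with mean $\nabla L(\theta_0)=4\Sigma\theta_0$. Maximality gives
$$L(\theta_0+\theta)-L(\theta_0)-\langle4\Sigma\theta_0,\theta\rangle\le2Q(\theta).$$
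Thus the image of $\eta'$ under $\Sigma^{-1/2}$ satisfies the hypothesis of (T3).

By Jensen's inequality and (9), $-\int\langle\theta_0,x\rangle d\rho\le2p$. Therefore
$$H(\rho|\eta')=H(\rho|\eta)-\int\langle\theta_0,x\rangle\,d\rho+L(\theta_0)\le5p.$$
Since $\nu_i\le2\rho$, it follows that $H(\nu_0|\eta')+H(\nu_1|\eta')\le10p+2\log2$. By (T3) and the triangle inequality for $W_2$, some coupling $(Y_0',Y_1')$ of $\nu_0,\nu_1$ satisfies
$$\mathbb E|\Sigma^{-1/2}(Y_1'-Y_0')|^2\le Cp.$$

On $d^\perp$ we have $\Sigma=\kappa I$. So the component of $Y_1'-Y_0'$ in $d^\perp$ has second moment at most $C\kappa p$. In any single unit direction, $Y_0'+d$ and $Y_1'-d$ have tails at most $2e^{p-t^2/(4\kappa)}$, and hence second moments at most $C\kappa p$. Using this in the direction of $d$, if $d\neq0$, we obtain
$$\mathbb E|Y_1'-Y_0'-2d|^2\le C\kappa p.$$
This expression differs from $\mathbb E|Y_1'-Y_0'|^2$ by a quantity that depends only on the marginals. So the optimal coupling satisfies the same bound. Replacing $2d$ by $\mathbb EU$ can only decrease it. ∎

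**Theorem 9.** Let $p\ge2$ and
$$K_p=abZ_p\cap(Z_p+b\sqrt p\,B_2).$$
If $\pi$ is an optimal coupling whose marginals are at most $e^p\mu$, then
$$\pi\{(x,y):y-x\notin CK_p\}\le e^{-p}.$$

*Proof.* Suppose that $E=\{(x,y):\|y-x\|_{K_p}>M\}$ has $\pi(E)>e^{-p}$. We show that $M$ is bounded by a universal constant.

The marginals of $\pi_0=\pi(\cdot\,|E)$ are at most $e^{2p}\mu$. Apply Corollary 7 to the first marginal $\rho$ of $\pi_0$. This gives a $20p$-piece $\nu\le e^{22p}\rho$. Set
$$d\pi_1(x,y)=\frac{d\nu}{d\rho}(x)\,d\pi_0(x,y).$$
The second marginal $\rho'$ of $\pi_1$ is at most $e^{24p}\mu$. Corollary 7 gives a $240p$-piece $\nu'\le e^{264p}\rho'$. Set
$$d\pi_2(x,y)=\frac{d\nu'}{d\rho'}(y)\,d\pi_1(x,y).$$
The second marginal of $\pi_2$ is $\nu'$, and its first marginal is at most $e^{264p}\nu$. Thus both are $300p$-pieces. Moreover, $\pi_2$ is concentrated on $E$. It is optimal because it is dominated by a multiple of $\pi$.

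Let $U=y-x$ under $\pi_2$. Lemma 8 gives
$$\mathbb E|U-\mathbb EU|\le Cb\sqrt p.\tag{10}$$
The density bounds on the marginals give
$$(\mathbb E|\langle\theta,U\rangle|^p)^{1/p}\le2e^{300}h_p(\theta)\quad\text{for all }\theta.\tag{11}$$
In particular $\mathbb EU\in CZ_p$. With (10), this shows $\mathbb E\|U\|_{Z_p+b\sqrt pB_2}\le C$.

By (11), the set $T_p$ of Lemma 5(ii) satisfies
$$\mathbb E\max_{\theta\in T_p}|\langle\theta,U-\mathbb EU\rangle|\le C|T_p|^{1/p}\le C.$$
Lemma 5(ii) and (10) now give $\mathbb E\|U\|_{Z_p}\le C+Cab\le C'ab$. Hence $M\le\mathbb E\|U\|_{K_p}\le C$. ∎

## 6. Proof of Theorem 1

We prove that **(G) implies optimal concentration with constant $Cab$**. Properties (1)–(3) are invariant under invertible linear maps, so Theorem 1 then follows from (T4).

**Proof of (1).** Let $\mu(A)=e^{-q}>0$ and $\ell=\max(q,2)$. Take an optimal coupling of $\mu(\cdot\,|A)$ and $\mu$. By Theorem 9, the event $\{y-x\in Cab\,Z_\ell\}$ has probability at least $1-e^{-2}>3/4$.

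Conditioning on this event gives an optimal coupling $(Y_0,Y_1)$. Its marginals have relative entropies at most $q+\log(4/3)$ and $\log(4/3)$. For $0\le s\le1$, the law of $(1-s)Y_0+sY_1$ is concentrated on $A+sCab\,Z_\ell$. By displacement convexity, its relative entropy is at most $(1-s)q+\log(4/3)$. A probability measure concentrated on a set $D$ has relative entropy at least $-\log\mu(D)$. Hence
$$\mu(A+sCab\,Z_\ell)\ge\tfrac34e^{-(1-s)q}.$$

If $q\le2p$, take $s=1$, and the right side is $3/4$. Otherwise take $s=2p/q$, and it is $\frac34e^{2p}\mu(A)\ge e^p\mu(A)$. In both cases $sZ_\ell\subset CZ_p$ by (4). This proves (1) with $\beta_1=Cab$.

**Proof of (2).** Let $D$ be the complement of $A+\beta_1Z_p$. Then $D+\beta_1Z_p$ is disjoint from $A$. By (1),
$$\min\{e^p\mu(D),3/4\}\le1-\mu(A)\le1/2,$$
which gives (2).

**Proof of (3).** We compare with the exponential law, following [LW]. Let $\xi$ have density $\frac12e^{-|x|}$ and distribution function $\Phi$. Put $D_t=tZ_2$ for $0\le t<2$, and $D_t=Z_t$ for $t\ge2$. We claim that, with $\beta_2=C\beta_1$,
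$$\mu(A)\ge\Phi(x)\ \Longrightarrow\ \mu(A+\beta_2D_t)\ge\Phi(x+t).\tag{12}$$

For $t\ge2$, use (1) if $x+t\le0$, and (2) if $x\ge0$. In the remaining case apply (1) and then (2).

For $t<2$, use the Euclidean metric with unit ball $Z_2$. By (2) and (4), $\mu$ has exponential concentration in this metric with rate $c/\beta_1$. E. Milman's theorem [Mi] says that, for log-concave measures, this implies Cheeger's inequality with a comparable constant. The integrated form of Cheeger's inequality [BH] is
$$\mu(A+rZ_2)\ge\Phi\big(\Phi^{-1}(\mu(A))+cr/\beta_1\big).$$
This completes the proof of (12).

Next we bound $\Lambda^*$ on $D_t$. Jensen's inequality gives $\Lambda(\theta)\ge\log\cosh h_2(\theta)$. So for $0\le t\le1$ and $x\in tZ_2$,
$$\Lambda^*(x)\le\sup_{r\ge0}(tr-\log\cosh r)\le t^2.$$
For $t\ge2$, the function $y\mapsto\exp\max(y^{1/t},t)$ is convex on $[0,\infty)$. Jensen's inequality applied to $|\langle\theta,X\rangle|^t$ gives $e^{h_t(\theta)}\le2e^{t+\Lambda(\theta)}$. Thus $\Lambda^*\le2t$ on $Z_t$.

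Since $\Lambda^*$ is convex and vanishes at $0$, the function $\varphi=\Lambda^*(\cdot/(72\beta_2))$ satisfies
$$\varphi\le w(t):=\tfrac1{36}\min(t^2,|t|)\quad\text{on }\beta_2D_t,\qquad t\ge0.\tag{13}$$

Given $f$, let $g(x)=\inf\{r:\mu(f\le r)\ge\Phi(x)\}$. Then $g$ is nondecreasing, and $g(\xi)$ has the law of $f(X)$. By (12) and (13), for every real $y$ and $t\ge0$,
$$\mu\{f\square\varphi\le g(y-t)+w(t)\}\ge\Phi(y).$$
Because $g$ is nondecreasing, the infimum of $g(y-t)+w(t)$ over $t\ge0$ is $(g\square w)(y)$. It follows that $(f\square\varphi)(X)$ is stochastically dominated by $(g\square w)(\xi)$. Maurey's inequality [Ma] states that
$$\mathbb Ee^{(g\square w)(\xi)}\,\mathbb Ee^{-g(\xi)}\le1.$$
This proves (3) with $\beta=72\beta_2$. ∎

## 7. Matrices

Give $\mathbb K^{m\times n}$ the inner product $\operatorname{Re}\operatorname{tr}(xy^*)$. The first assertion of Theorem 2 follows from Section 6 and the next proposition.

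**Proposition 10.** A right-unitarily invariant log-concave measure on $\mathbb K^{m\times n}$, $m\le n$, has an invertible linear image satisfying (G) with $a,b\le C$.

*Proof.* Multiply $X$ on the left by a fixed matrix so that $\mathbb EXX^*=nI_m$. This preserves the invariance. Then $X$ has the law of $PU$, where $P=(XX^*)^{1/2}$, and $U$ is independent of $P$ and uniform on $\{U:UU^*=I_m\}$.

For a unit vector $v\in\mathbb K^m$, the vector $Y=X^*v$ is log-concave and rotation invariant, with $\mathbb E|Y|^2=n$. Its centroid body $Z_n(Y)$ is a Euclidean ball in real dimension at least $n$. By Theorem 3(a) and comparison of volumes, its radius is at most $C\sqrt n$. Hence (T1) gives $(\mathbb E|Y|^n)^{1/n}\le C\sqrt n$.

The unit sphere of $\mathbb K^m$ has a $\frac12$-net with at most $25^n$ points. It follows that $\mathbb E\|P\|_{\rm op}\le C\sqrt n$. Also $|Pv|=|Y|$, and $\mathbb E|Y|\ge c\sqrt n$ by Borell's lemma. By Cauchy–Schwarz,
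$$\mathbb E\langle Pv,v\rangle\ge\mathbb E\frac{|Pv|^2}{\|P\|_{\rm op}}\ge\frac{(\mathbb E|Pv|)^2}{\mathbb E\|P\|_{\rm op}}\ge c\sqrt n.$$

We now use the contraction argument of Marcus and Pisier [MP]. Given a seminorm, put $\psi(M)=\mathbb E\|MU\|$ for $m\times m$ matrices $M$. This is a seminorm invariant under right multiplication by unitaries. Every contraction is an average of unitaries, so $\psi(MM')\le\|M'\|_{\rm op}\psi(M)$. Therefore
$$c\sqrt n\,\psi(I)\le\psi(\mathbb EP)\le\mathbb E\psi(P)\le C\sqrt n\,\psi(I).$$
In other words,
$$\mathbb E\|X\|\asymp\sqrt n\,\mathbb E\|U\|.\tag{14}$$
The same estimate applies to a standard Gaussian matrix, which gives (G). ∎

*Proof of the explicit bounds in Theorem 2.* Let $X$ be uniform on $R\mathbb B_r$, with $R$ chosen so that $\mathbb EXX^*=nI_m$. By (14) for the Schatten $r$-norm, $R\asymp\sqrt n\,m^{1/r}$. Put $\tau=\sqrt n\,(p/n)^{1/r}$. It suffices to prove
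$$Z_p\subset C(\sqrt p\,\mathbb B_2+\tau\mathbb B_r)\quad(r\le2),\qquad Z_p\subset C(\sqrt p\,\mathbb B_2\cap\tau\mathbb B_r)\quad(r\ge2).\tag{15}$$

Set $q=C_0p$ and $k=\lceil C_3q/n\rceil$, with $C_3\ge1$ large. If $k>m$, then $p\ge cmn$, and (15) follows from $Z_p\subset R\mathbb B_r$. So assume $k\le m$. Write $s_1\ge\dots\ge s_m$ for singular values.

*Step 1: the small singular values.* Let $v\in Z_q$, and let $O$ be a Haar-distributed unitary $n\times n$ matrix. The orbit $\{vO\}$ lies in $Z_q$. By Lemma 5(i) and invariance,
$$\mathbb P(|vO-v|\le C\sqrt q)\ge e^{-q}.$$
The linear statistic $\langle vO,v\rangle=\operatorname{Re}\operatorname{tr}(v^*vO)$ has tails at most $2\exp(-cnt^2/|v^*v|^2)$ [Me, Chapter 5]. Since $|vO-v|^2=2|v|^2-2\langle vO,v\rangle$, we obtain
$$|v|^2\le Cq+C\sqrt{q/n}\;|v^*v|.$$

Apply this to the matrix $v'$ obtained from $v$ by replacing each $s_i$ with $\min(s_i,s_k)$. It belongs to $Z_q$, by convexity and two-sided unitary invariance. It also satisfies $|v'^*v'|\le s_k|v'|\le|v'|^2/\sqrt k$. For $C_3$ large, we conclude that
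$$\sum_i\min\big(s_i(v),s_k(v)\big)^2\le Cq\qquad(v\in Z_q).\tag{16}$$
If $k=1$, then $p\le n$, and (16) proves (15). So assume $k\ge2$. Then $k\asymp p/n$, and (16) gives $s_k\le C\sqrt n$ on $Z_q$.

*Step 2: the large singular values.* We claim that
$$\Big(\sum_{i\le k}s_i(v)^r\Big)^{1/r}\le C\tau\qquad(v\in Z_p).\tag{17}$$
This is immediate for $r=\infty$, so let $r<\infty$. With $d=\dim_{\mathbb R}\mathbb K$, Lebesgue measure induces on ordered singular values a density proportional to
$$j(s)=\prod_is_i^{d(n-m+1)-1}\prod_{i<l}(s_i-s_l)^d(s_i+s_l)^d;$$
see [JKP, §2.2].

Let $\mathcal T$ replace $s_i$ by $(s_i+s_k)/2$ for $i\le k$ and fix the other coordinates. This injective linear map preserves the ordering. It reduces each linear factor of $j$ by a factor of at most $2$, and it fixes the factors involving only indices above $k$. Counting factors gives
$$j(\mathcal Ts)\,|\det\mathcal T|\ge2^{-4kn}j(s).$$
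By convexity, $\mathcal T$ reduces $\sum_is_i^r$ by at least $\frac12\sum_{i\le k}(s_i^r-s_k^r)$. Changing variables and using the homogeneity of volume,
$$\mathbb P\Big(\sum_{i\le k}\big(s_i(X)^r-s_k(X)^r\big)\ge2\cdot4^r\frac kmR^r\Big)\le2^{4kn}\Big(1-4^r\frac km\Big)_+^{dmn/r}\le e^{-kn}\le e^{-q}.$$
Here we used $4^r/r\ge4$ and $16e^{-4}<e^{-1}$.

Since $\mathbb E\|X\|_{\rm op}\le C\sqrt n$, (6) and Step 1 show that $s_k(X)\le C\sqrt n$ with probability at least $1-e^{-q}$. Hence the convex set
$$\Big\{x:\Big(\sum_{i\le k}s_i(x)^r\Big)^{1/r}\le C\tau\Big\}$$
has measure at least $1-2e^{-q}$. By (5) it meets every half-space $\{\langle\theta,x\rangle\ge h_p(\theta)/2\}$. So it contains $Z_p/2$, which proves (17).

*Step 3: conclusion.* Split $v\in Z_p$ as $v_1+v_2$, where $v_1$ carries the largest $k$ singular values. By (16) and (17),
$$v_1\in C\tau\mathbb B_r,\qquad|v_2|\le C\sqrt p,\qquad\|v_2\|_{\rm op}\le C\sqrt n.$$
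This proves (15) for $r\le2$. For $r\ge2$, Hölder's inequality gives $|v_1|\le Ck^{1/2-1/r}\tau\le C\sqrt p$. Also, the Schatten $r$-norm of $v_2$ is at most $\|v_2\|_{\rm op}^{1-2/r}|v_2|^{2/r}\le C\tau$. This proves (15) for $r\ge2$. ∎
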